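\documentclass[11pt]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\si}{\sigma}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{A transitive operator with an intransitive inverse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an invertible Hilbert space operator $T$ such that $T$ has no nontrivial closed invariant subspace, while $T^n$ has one for every integer $n\ne1$. This gives a negative solution of the third of Halmos's ten problems. We also show that a compact subset of the closed unit disc is the spectrum of a contraction without nontrivial invariant subspaces if and only if it is nonempty, connected and does not contain the unit circle.
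\end{abstract}
\maketitle

\section{Introduction}

A bounded linear operator on a complex Banach space is called transitive if its only closed invariant subspaces are $\{0\}$ and the whole space, and intransitive otherwise. Transitive operators on infinite-dimensional Banach spaces were first found by Enflo \cite{E} and Read \cite{R}. The Hilbert space case was settled only in December 2026.

\begin{theorem}[\cite{C}]\label{ISP}
There is a transitive operator on the separable infinite-dimensional Hilbert space.
\end{theorem}

Versions for $L^p$-spaces and for quasinilpotent operators have since appeared in \cite{MG} and \cite{Q}.

The third problem in Halmos's list \cite{H} of 1970 asks whether the inverse of an invertible intransitive Hilbert space operator must be intransitive. For recent work on it see \cite{JJW}. There is a companion question for squares: does $T$ have a nontrivial invariant subspace whenever $T^2$ has one? For operators on $\ell^1$, the behaviour of transitivity under analytic functions was studied in \cite{GR}.

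A counterexample to either question has to be transitive, but Theorem \ref{ISP} does not by itself provide one. Indeed, if $0$ belongs to the unbounded component of $\CC\setminus\si(T)$, then each of $T$ and $T^{-1}$ is a norm limit of polynomials in the other, and the two operators have the same invariant subspaces. In particular, translates of quasinilpotent operators are of no use. One needs a transitive operator whose spectrum surrounds the origin, together with a reason for its inverse to be intransitive.

Our reason will be the following theorem of Brown, Chevreau and Pearcy.

\begin{theorem}[\cite{BCP}]\label{BCP}
A Hilbert space contraction whose spectrum contains the unit circle is intransitive.
\end{theorem}

Inverses and roots of contractions with large spectrum had earlier been connected with the invariant subspace problem by Foia\c s, Pearcy and Sz.-Nagy \cite{FPS}.

We construct transitive operators with a prescribed spectrum and with prescribed bounds for the norms of finitely many rational functions (Theorem \ref{general}). As a consequence, there is an invertible transitive $T$ such that $T^n$ is intransitive for every integer $n\ne1$ (Theorem \ref{halmos}). So both questions have a negative answer. Moreover, Theorem \ref{BCP} and connectedness turn out to be the only restrictions on the spectrum of a transitive contraction (Theorem \ref{spectra}), and the only rational functions that always preserve transitivity are the polynomials of degree one (Theorem \ref{rational}).

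The proof combines two ideas. The first is the one by which M\"uller \cite{M}, following Popov and Tcaciuc \cite{PT} and Tcaciuc \cite{T}, produced invariant half-spaces: if a resolvent vector has large norm, then a small perturbation of rank one makes it an exact eigenvector. We apply this to a long Jordan cell and to its adjoint. The result is that the eigenvalue of a matrix can be carried to any other point of a given domain, at the cost of an arbitrarily small perturbation and a direct summand whose functional calculus is controlled by that domain (Lemma \ref{move}). This lemma is a finite-dimensional relative of Herrero's results on limits of nilpotent operators \cite{He}.

The second idea is the inductive scheme of \cite{C}, which we use in the form presented in \cite{MG}. The tower of Jordan cells, the diagonal embeddings, properties (iv) and (v) of Proposition \ref{step}, and the averaging argument at the end of the proof of Theorem \ref{general} are all taken from there. In that scheme the inductive step is obtained from an algebraic construction with commuting nilpotent matrices. We obtain it instead from Lemma \ref{move} and Runge's theorem, and this is what gives control of the spectrum and of the norms. No result of \cite{C} or \cite{MG} is assumed below.

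\section{Preliminaries}

Hilbert spaces are complex and subspaces are closed. The open unit disc and the unit circle are denoted by $\DD$ and $\TT$. For a function $f$ on a set $M$ write $\|f\|_M=\sup_M|f|$.

We say that a family of functions is \emph{bounded near} a compact set $L\subset\CC$ if its members are holomorphic and uniformly bounded on one open neighbourhood of $L$. Such a family is equicontinuous on a smaller neighbourhood. A bounded subset of a finite-dimensional space of polynomials is bounded near every compact set.

If $\Omega\subset\CC$ is a bounded domain and $\mu\in\Omega$, then there is a holomorphic surjection $\varphi:\DD\to\Omega$ with $\varphi(0)=\mu$, namely a universal covering map. We also need three other classical results.

\begin{theorem}[von Neumann]\label{vN}
If $N$ is a Hilbert space contraction and $f$ is holomorphic near $\overline\DD$, then $\|f(N)\|\le\|f\|_{\overline\DD}$.
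\end{theorem}

\begin{theorem}[Runge]\label{runge}
If $L\subset\CC$ is compact and $w$ lies in the unbounded component of $\CC\setminus L$, then $(z-w)^{-1}$ is a uniform limit of polynomials on $L$.
\end{theorem}

\begin{theorem}[Janiszewski]\label{jan}
Let $L_1,L_2\subset\CC$ be compact sets with exactly one common point. If $w$ lies in the unbounded components of both $\CC\setminus L_1$ and $\CC\setminus L_2$, then it lies in the unbounded component of $\CC\setminus(L_1\cup L_2)$.
\end{theorem}

In the next lemma the underlying space may depend on $m$.

\begin{lemma}\label{pert}
Let $M$ be a compact subset of an open set $\Omega\subset\CC$. Let $S_m,D_m$ be operators with spectra in $M$ such that $\|S_m-D_m\|\to0$. Suppose that $\sup_m\|(D_m-z)^{-1}\|$ is locally bounded on $\CC\setminus M$. Then $\|f(S_m)-f(D_m)\|\to0$, uniformly for $f$ in any uniformly bounded family of holomorphic functions on $\Omega$.
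\end{lemma}

\begin{proof}
Fix a cycle in $\Omega\setminus M$ surrounding $M$ in $\Omega$. By the Neumann series, $\|(S_m-z)^{-1}-(D_m-z)^{-1}\|\to0$ uniformly on this cycle. Now apply the Cauchy formula.
\end{proof}

By a \emph{block at} $s\in\CC$ we mean an operator $X$ on a finite-dimensional Hilbert space with $\si(X)=\{s\}$. For such an operator put
$$
\cA(X)=\{p(X): p\hbox{ a polynomial},\ p(s)=0\},\qquad
\cB(X)=\{A\in\cA(X):\|A\|\le1\}.
$$

Suppose that a block $X$ at $s$ is upper triangular in a basis $e_1,\dots,e_d$ and that all entries immediately above the diagonal are nonzero. Then $X$ is similar to a single Jordan cell. Its invariant subspaces are exactly the spaces $E_k=\bigvee_{j\le k}e_j$ $(0\le k\le d)$, and $(X-s)E_k=E_{k-1}$ for $k\ge1$. Consequently,
\begin{equation}\label{cell}
v\notin E_k\quad\Longrightarrow\quad \cA(X)v\supset E_k .
\end{equation}

\section{Main result}

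The sets that we realize as spectra are the following ones.

\begin{definition}
Let $f_1,\dots,f_r$ be rational functions and
$$
G=\{z\in\CC:|f_j(z)|<1\hbox{ for }j=1,\dots,r\}.
$$
A compact set $K\subset\overline G$ is \emph{admissible} for $f_1,\dots,f_r$ if
\begin{itemize}
\item[(a)] $K$ has arbitrarily small open neighbourhoods $W_0$ such that $W_0\cap G$ is connected;
\item[(b)] there are $z_0\in K$ and $z_1\ne z_0$ such that the half-open segment $(z_0,z_1]$ lies both in $G$ and in the unbounded component of $\CC\setminus K$.
\end{itemize}
\end{definition}

Note that the functions $f_j$ have no poles in $K$. Until the end of the proof of Theorem \ref{general} we fix $f_1,\dots,f_r$ and an admissible set $K$. After an affine change of the variable we may assume that $z_0=0$ and $z_1=1$.

We start with the lemma that moves eigenvalues.

\begin{lemma}\label{move}
Let $\Omega$ be a bounded domain, let $a,\mu\in\Omega$, and let $X$ be a block at $a$ on a space $H$. Then there are a compact set $M\subset\Omega$ containing $a$ and $\mu$, operators $Y_m$ on finite-dimensional Hilbert spaces, and blocks $S_m$ at $\mu$ $(m\ge2)$ such that
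\begin{itemize}
\item[(i)] $\|S_m-X\oplus Y_m\|\to0$;
\item[(ii)] $\si(Y_m)\subset M$, and $\|f(Y_m)\|\le\|f\|_M$ for every $f$ holomorphic near $M$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $J$ be the nilpotent shift on $\CC^m$, so that $Je_k=e_{k+1}$ for $k<m$ and $Je_m=0$. Consider the normalized resolvent vector
$$
x=\frac{(I-J)^{-1}e_1}{\|(I-J)^{-1}e_1\|}=\frac{e_1+\dots+e_m}{\sqrt m}.
$$
Then $(I-J)x=e_1/\sqrt m$ and $(I-J^*)x=e_m/\sqrt m$. Let $P$ be the orthogonal projection onto $\CC x$, and let $N$ be the compression of $J$ to $x^\perp$. The contraction $Z=1\oplus N$ on $\CC x\oplus x^\perp$ satisfies
$$
J-Z=(J-I)P+P(J-I)(I-P).
$$
So $\|J-Z\|\le2/\sqrt m$.

Choose a holomorphic map $\varphi:\DD\to\Omega$, $\varphi(z)=\sum_kc_kz^k$, and a point $w\in\DD$ such that $\varphi(0)=\mu$ and $\varphi(w)=a$. Put $M=\varphi(|w|\overline\DD)$. We have $\si(\varphi(wJ))=\{\mu\}$ and $\varphi(wZ)=a\oplus\varphi(wN)$. Since $J$ and $Z$ are contractions,
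\begin{equation}\label{close}
\|\varphi(wJ)-\varphi(wZ)\|\le\frac2{\sqrt m}\sum_kk|c_k||w|^k\to0\qquad(m\to\infty).
\end{equation}

Write $H\otimes\CC^m=H\oplus(H\otimes x^\perp)$, where $H$ is identified with $H\otimes x$, and set
$$
S_m=I\otimes\varphi(wJ)+(X-a)\otimes P,\qquad Y_m=I\otimes\varphi(wN).
$$
The operator $X-a$ is strictly upper triangular in some basis of $H$. In the corresponding decomposition of $H\otimes\CC^m$, the operator matrix of $S_m$ is upper triangular with all diagonal entries equal to $\varphi(wJ)$. Hence $S_m$ is a block at $\mu$. Further,
$$
X\oplus Y_m=I\otimes\varphi(wZ)+(X-a)\otimes P,
$$
so (i) follows from \eqref{close}. Statement (ii) follows from the spectral mapping theorem and from Theorem \ref{vN}, applied to $N$ and the function $z\mapsto f(\varphi(wz))$.
\end{proof}

The next lemma says that a polynomial can act independently on two nearby copies of a block and still be small on $K$.

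\begin{lemma}\label{jets}
Let $0<\e<s\le1$, $\delta>0$ and $L=K\cup[0,s]$. Let $X$ be a block at $s$. Then to each pair $A_-,A_+\in\cB(X)$ one can assign a polynomial $p$ such that
$$
p(X)=A_-,\qquad p(X-\e)=A_+,\qquad \|p\|_L\le\delta,
$$
in such a way that these polynomials form a bounded subset of a finite-dimensional space.
\end{lemma}

\begin{proof}
Let $\{a,b\}=\{s,s-\e\}$. By (b) and Theorem \ref{jan}, the point $a+iy$ lies in the unbounded component of $\CC\setminus L$ for all small $y>0$. The function
$$
h_y(z)=\frac{-iy}{z-a-iy}
$$
satisfies $h_y(a)=1$. If $y\le\dist(a,K)/2$, then $|z-a|\le2|z-a-iy|$ on $L$, and so $\|(z-a)h_y\|_L\le2y$. By Theorem \ref{runge}, there are polynomials $h$ with $h(a)=1$ and with $\|(z-a)h\|_L$ as small as we please.

Let $q$ be the dimension of the space on which $X$ acts. For $1\le k\le q$ and $c\in\CC$ consider the polynomial
\begin{equation}\label{corr}
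\frac c{k!}(z-a)^k\Bigl(\frac{z-b}{a-b}\Bigr)^{q+1}h(z).
\end{equation}
It vanishes to order at least $q+1$ at $b$ and to order at least $k$ at $a$, and its $k$-th derivative at $a$ equals $c$. Its norm on $L$ can be made arbitrarily small by the choice of $h$. Add such polynomials successively for $k=1,\dots,q$, first with $a=s$ and then with $a=s-\e$. In this way we obtain a polynomial which vanishes at $s$ and $s-\e$, has prescribed derivatives of orders $1,\dots,q$ at both points, and is arbitrarily small on $L$.

Let $g_-,g_+$ be polynomials vanishing at $s$. Prescribe the derivatives of $p$ at $s$ and at $s-\e$ to be those of $g_-$ and of $g_+$ at $s$, respectively. Then $p(X)=g_-(X)$ and $p(X-\e)=g_+(X)$. Do this for each element of a basis of $\cA(X)\oplus\cA(X)$ and extend the assignment linearly. If the polynomials assigned to the basis are small enough on $L$, then all polynomials assigned to the bounded set $\cB(X)\times\cB(X)$ satisfy $\|p\|_L\le\delta$.
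\end{proof}

We can now carry out the inductive step.

\begin{proposition}\label{step}
Let $0<s\le1$ and $L=K\cup[0,s]$. Let $X$ be a block at $s$ on a space $H$ with $\|f_j(X)\|<1$ for all $j$. Let $\cF$ be a family bounded near $L$, let $\la\in K$ and $\eta>0$. Then there are a block $S$ at $s/2$ on a space $H'$ and isometries $U_-,U_+:H\to H'$ with orthogonal ranges such that
\begin{itemize}
\item[(i)] $\|f_j(S)\|<1$ for all $j$;
\item[(ii)] for every $f\in\cF$,
$$
\|f(S)U_\pm-U_\pm f(X)\|\le\eta,\qquad \|f(S)\|\le\max\{\|f(X)\|,\|f\|_L\}+\eta;
$$
\item[(iii)] $\|(S-\la)x\|\le\eta$ for some unit vector $x\in H'$;
\item[(iv)] for all $A_-,A_+\in\cB(X)$ there is $A\in\cB(S)$ with
$$
\|A-U_-A_-U_-^*-U_+A_+U_+^*\|\le\eta;
$$
\item[(v)] if $v,w\in H'$, $U_-^*v\ne0$ and $U_+^*w\ne0$, then $\langle Av,w\rangle\ne0$ for some $A\in\cB(S)$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $\delta=\eta/8$. By the Cauchy formula we can choose $\e\in(0,s/2)$ so small that $\|f_j(X-\e)\|<1$ for all $j$ and
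\begin{equation}\label{eps}
\|f(X-\e)-f(X)\|\le\delta\qquad(f\in\cF).
\end{equation}
Let $\cQ$ be the set of polynomials given by Lemma \ref{jets} for $X$, $\e$ and $\delta$. The family $\cF\cup\cQ$ is bounded near $L$. So there is a bounded open set $W\supset L$ on which this family is holomorphic and uniformly bounded, and
\begin{equation}\label{nbhd}
\|f\|_W\le\|f\|_L+\delta\qquad(f\in\cF\cup\cQ).
\end{equation}

By (a), there is an open set $W_0$ with $K\subset W_0\subset W$ such that $W_0\cap G$ is connected. Since $0\in K$ and $(0,s]\subset G$, the set $(W_0\cap G)\cup(0,s]$ is a connected subset of $W\cap G$. Let $\Omega$ be the component of $W\cap G$ that contains it. Since $\la\in K\subset\overline G$, there is $\la'\in\Omega$ with $|\la'-\la|\le\delta$.

Apply Lemma \ref{move}, with this $\Omega$ and with $\mu=s/2$, to the three blocks $X$, $X-\e$ and $\la'$, the last one acting on $\CC$. We obtain blocks $S_m^-$, $S_m^+$, $S_m^0$ at $s/2$, acting on spaces $E_m^-\supset H$, $E_m^+\supset H$ and $E_m^0\supset\CC$. Let $M\subset\Omega$ be the union of the three compact sets provided by the lemma. Put $H'_m=E_m^+\oplus E_m^-\oplus E_m^0$, and let $U_\pm$ be the inclusions of $H$ into $E_m^\pm\subset H_m'$.

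Choose an orthonormal basis of $H_m'$ that begins with a basis of $E_m^+$ and in which $S_m^+\oplus S_m^-\oplus S_m^0$ is upper triangular. Change the entries immediately above the diagonal by at most $1/m$, so that all of them become nonzero. Call the resulting operator $S_m$. It is a block at $s/2$, and $\|S_m-D_m\|\to0$, where
$$
D_m=X\oplus(X-\e)\oplus Y_m
\quad\hbox{on}\quad U_-H\oplus U_+H\oplus(U_-H\oplus U_+H)^\perp.
$$
Here $Y_m$ is the direct sum of the scalar $\la'$ and the three summands added by Lemma \ref{move}. Thus $\la'$ is an eigenvalue of $Y_m$, $\si(Y_m)\subset M$, and $\|f(Y_m)\|\le\|f\|_M$ for all $f$ holomorphic near $M$. In particular, the resolvents of $D_m$ are locally bounded on $\CC\setminus M$, uniformly in $m$. By Lemma \ref{pert},
\begin{equation}\label{unif}
\|f(S_m)-f(D_m)\|\to0\quad\hbox{uniformly for }f\in\cF\cup\cQ\cup\{f_1,\dots,f_r\}.
\end{equation}

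Since $M$ is a compact subset of $G$, we have
$$
\|f_j(D_m)\|\le\max\{\|f_j(X)\|,\|f_j(X-\e)\|,\|f_j\|_M\}<1,
$$
and the maximum does not depend on $m$. Fix $m$ so large that $\|f_j(S_m)\|<1$ for all $j$, that $\|S_m-D_m\|\le\delta$, and that all the norms in \eqref{unif} are at most $\delta$. Set $S=S_m$ and $H'=H_m'$.

Then (i) holds, and (ii) follows from \eqref{eps} and \eqref{nbhd}. For (iii), take a unit eigenvector of $D_m$ corresponding to $\la'$.

To prove (iv), put $B=U_-A_-U_-^*+U_+A_+U_+^*$, and let $p\in\cQ$ be the polynomial assigned to $A_-,A_+$. Then $p(D_m)=A_-\oplus A_+\oplus p(Y_m)$, and $\|p(Y_m)\|\le2\delta$ by \eqref{nbhd}. So $\|p(S)-B\|\le3\delta$. As $|p(s/2)|\le\delta$, the operator $A'=p(S)-p(s/2)\in\cA(S)$ satisfies $\|A'-B\|\le4\delta$. Since $\|B\|\le1$, the operator $A=A'/(1+4\delta)$ belongs to $\cB(S)$, and $\|A-B\|\le8\delta=\eta$.

Finally, let $v,w$ be as in (v). Since $U_-H\perp E_m^+$, we have $v\notin E_m^+$. By \eqref{cell}, $\cA(S)v\supset E_m^+\supset U_+H$. The vector $w$ is not orthogonal to $U_+H$, and (v) follows.
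\end{proof}

\begin{theorem}\label{general}
Let $K$ be admissible for rational functions $f_1,\dots,f_r$. Then there is a transitive operator $T$ on a separable infinite-dimensional Hilbert space such that $\si(T)=K$ and $\|f_j(T)\|\le1$ for $j=1,\dots,r$.
\end{theorem}

\begin{proof}
Put $s_n=2^{1-n}$ and $L_n=K\cup[0,s_n]$. Choose a sequence $(\la_n)$ in $K$ that has every point of $K$ as a cluster point. We construct blocks $T_n$ at $s_n$ on spaces $H_n$, with $\|f_j(T_n)\|<1$ for all $j$, together with numbers $\kappa_n>0$. Start with $H_1=\CC$, $T_1=1$ and $\kappa_1=1$.

Suppose that $T_n$ and $\kappa_n$ have been constructed. By Lemma \ref{jets}, there is a bounded subset $\cP_n$ of a finite-dimensional space of polynomials such that
$$
\cB(T_n)=\{p(T_n):p\in\cP_n\},\qquad \|p\|_{L_n}\le1\quad(p\in\cP_n).
$$
The family
$$
\cF_n=\{z\}\cup\cP_1\cup\dots\cup\cP_n\cup\{(z-w)^{-1}:\dist(w,L_n)\ge1/n\}
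$$
is bounded near $L_n$. Apply Proposition \ref{step} to $T_n$, $\cF_n$, $\la_n$ and
$$
\eta_n=2^{-n-2}\min\{\kappa_1,\dots,\kappa_n\}.
$$
We get a block $T_{n+1}$ on a space $H_{n+1}$ and isometries $U_{n,\pm}:H_n\to H_{n+1}$.

Call a pair of vectors $v,w\in H_{n+1}$ \emph{good} if
$$
\|v\|\le2,\qquad\|w\|\le2,\qquad\|U_{n,-}^*v\|\ge1/2,\qquad\|U_{n,+}^*w\|\ge1/2.
$$
The good pairs form a compact set. On this set the continuous function $\max\{|\langle Av,w\rangle|:A\in\cB(T_{n+1})\}$ is positive, by (v). Let $\kappa_{n+1}>0$ be its minimum. This completes the induction. Note that
\begin{equation}\label{sum}
\sum_{n\ge b}\eta_n\le\kappa_b/4\qquad(b\ge1).
\end{equation}

Identify $H_n$ with a subspace of $H_{n+1}$ by means of the isometry $(U_{n,-}+U_{n,+})/\sqrt2$. Let $H$ be the completion of $\bigcup_nH_n$, and let $P_n$ be the orthogonal projection onto $H_n$. The space $H$ is separable, and it is infinite-dimensional because $\dim H_{n+1}\ge2\dim H_n$.

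Let $f\in\cF_N$. The families $\cF_n$ increase and the sets $L_n$ decrease. So (ii) gives, for all $n\ge N$,
\begin{equation}\label{bound}
\|f(T_n)\|\le\max\{\|f(T_N)\|,\|f\|_{L_N}\}+1
\end{equation}
and
\begin{equation}\label{cauchy}
\|f(T_{n+1})h-f(T_n)h\|\le2\eta_n\|h\|\qquad(h\in H_n).
\end{equation}
Hence the operators $f(T_n)P_n$ are uniformly bounded and converge strongly. Let $T$ be the strong limit of $T_nP_n$. Then $p(T_n)P_n\to p(T)$ strongly for every polynomial $p$.

\smallskip
We first determine the spectrum. If $w\notin K$, then $(z-w)^{-1}\in\cF_N$ for large $N$. So $(T_n-w)^{-1}P_n$ converges strongly to a bounded operator. Multiplication is strongly continuous on bounded sets, so this operator is a two-sided inverse of $T-w$. Thus $\si(T)\subset K$. It follows also that $f_j(T_n)P_n\to f_j(T)$ strongly, and hence $\|f_j(T)\|\le1$.

By (iii) and \eqref{cauchy}, there are unit vectors $x_n\in H_{n+1}$ with
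$$
\|(T-\la_n)x_n\|\le\eta_n+2\sum_{k>n}\eta_k\to0.
$$
So every cluster point of $(\la_n)$ belongs to $\si(T)$. Hence $\si(T)=K$.

\smallskip
It remains to prove that $T$ is transitive. Let $\xi,\zeta\in H$ be unit vectors. It is enough to find a polynomial $p$ with $\langle p(T)\xi,\zeta\rangle\ne0$. Write $\xi_n=P_n\xi$ and $\zeta_n=P_n\zeta$. Fix $b\ge2$ such that
$$
\|\xi-\xi_{b-1}\|\le1/20,\qquad\|\zeta-\zeta_{b-1}\|\le1/20.
$$
Regard $\xi_{b-1}$ and $\zeta_{b-1}$ as vectors in $H_b$. Then $\|U_{b-1,-}^*\xi_{b-1}\|$ and $\|U_{b-1,+}^*\zeta_{b-1}\|$ are both at least $19/(20\sqrt2)>5/8$. Consequently, a pair $v,w\in H_b$ is good whenever $\|v-\xi_{b-1}\|\le1/8$ and $\|w-\zeta_{b-1}\|\le1/8$.

Let $k\ge1$ and $N=b+k$. For $\alpha=(\alpha_1,\dots,\alpha_k)\in\{-,+\}^k$ put
$$
U_\alpha=U_{N-1,\alpha_k}\cdots U_{b,\alpha_1}:H_b\to H_N.
$$
These are isometries with mutually orthogonal ranges, and the inclusion of $H_b$ into $H_N$ equals $2^{-k/2}\sum_\alpha U_\alpha$. Define
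$$
v_\alpha=2^{k/2}U_\alpha^*\xi_N,\qquad w_\alpha=2^{k/2}U_\alpha^*\zeta_N.
$$
Then
$$
2^{-k}\sum_\alpha\|v_\alpha-\xi_{b-1}\|^2=\sum_\alpha\|U_\alpha^*(\xi_N-\xi_{b-1})\|^2\le\|\xi_N-\xi_{b-1}\|^2\le\frac1{400}.
$$
So the proportion of those $\alpha$ for which $\|v_\alpha-\xi_{b-1}\|>1/8$ is at most $64/400<1/4$. The same holds for $w_\alpha$ and $\zeta_{b-1}$. Therefore at least half of the pairs $v_\alpha,w_\alpha$ are good.

For each good pair choose $A_\alpha\in\cB(T_b)$ such that $\langle A_\alpha v_\alpha,w_\alpha\rangle$ is real and at least $\kappa_b$. For the other pairs put $A_\alpha=0$. The operator $B=\sum_\alpha U_\alpha A_\alpha U_\alpha^*$ satisfies
$$
\langle B\xi_N,\zeta_N\rangle=2^{-k}\sum_\alpha\langle A_\alpha v_\alpha,w_\alpha\rangle\ge\kappa_b/2.
$$

Every operator of the form $\sum_\alpha U_\alpha A_\alpha U_\alpha^*$ with $A_\alpha\in\cB(T_b)$ lies within $\eta_b+\dots+\eta_{N-1}$ of $\cB(T_N)$. For $k=1$ this is (iv). For larger $k$, split the sum according to the sign $\alpha_k$, approximate the two resulting operators on $H_{N-1}$ by elements of $\cB(T_{N-1})$, and apply (iv) once more. The two earlier errors act on orthogonal subspaces, so the norm of their sum is the larger of their norms.

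By \eqref{sum}, there is therefore $p\in\cP_N$ with $\|p(T_N)-B\|\le\kappa_b/4$. Thus $|\langle p(T_N)\xi_N,\zeta_N\rangle|\ge\kappa_b/4$. By \eqref{bound} we have $\|p(T)\|\le2$, and \eqref{cauchy} gives $\|p(T)\xi_N-p(T_N)\xi_N\|\le2\sum_{n\ge N}\eta_n$. Hence
$$
|\langle p(T)\xi,\zeta\rangle|\ge\frac{\kappa_b}4-2\sum_{n\ge N}\eta_n-2\|\xi-\xi_N\|-2\|\zeta-\zeta_N\|.
$$
Since $b$ is fixed, the right-hand side is positive for large $N$.
\end{proof}

We now solve Halmos's problem.

\begin{theorem}\label{halmos}
There is an invertible operator $T$ on a separable infinite-dimensional Hilbert space such that $T$ is transitive and $T^n$ is intransitive for every integer $n\ne1$. In particular, $T^{-1}$ is an intransitive operator with a transitive inverse.
\end{theorem}

\begin{proof}
Take $f_1(z)=z$ and $f_2(z)=1/(2z)$, so that $G=\{z:1/2<|z|<1\}$. Let
$$
K=\tfrac12\TT\cup[\tfrac12,1]\cup\{e^{i\theta}:|\theta|\le\pi/2\}.
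$$
For small $\delta>0$ let $W_0$ be the union of the three sets
\begin{gather*}
\{z:\bigl||z|-\tfrac12\bigr|<\delta\},\qquad
\{z:\tfrac12-\delta<|z|<1+\delta,\ |\arg z|<\delta\},\\
\{z:\bigl||z|-1\bigr|<\delta,\ |\arg z|<\pi/2+\delta\}.
\end{gather*}
Their intersections with $G$ are connected, and the second intersection meets the other two. So (a) holds. Condition (b) holds with $z_0=-1/2$ and $z_1=-3/4$.

Theorem \ref{general} gives a transitive operator $T$ with $\si(T)=K$, $\|T\|\le1$ and $\|(2T)^{-1}\|\le1$. The operators $T^n$ $(n\ge2)$ and $(2T)^{-n}$ $(n\ge1)$ are contractions whose spectra contain $\TT$. They are intransitive by Theorem \ref{BCP}. The case $n=0$ is trivial.
\end{proof}

For $n\ne0$, neither $T^n$ nor its adjoint has an eigenvalue, because $T$ is transitive. So all the nontrivial invariant subspaces of $T^n$ have infinite dimension and infinite codimension.

The same construction gives a converse of Theorem \ref{BCP}.

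\begin{theorem}\label{spectra}
A compact set $K\subset\overline\DD$ is the spectrum of a transitive contraction on an infinite-dimensional Hilbert space if and only if $K$ is nonempty, connected and does not contain $\TT$.
\end{theorem}

\begin{proof}
The conditions are necessary by the Riesz decomposition theorem and Theorem \ref{BCP}. Conversely, suppose that they hold. We show that $K$ is admissible for $f_1(z)=z$, where $G=\DD$.

Let $W_0$ be the open $\delta$-neighbourhood of $K$. Then $W_0\cap\DD$ is the union of the nonempty convex sets $\{u\in\DD:|u-z|<\delta\}$, $z\in K$. Two of these sets intersect whenever the corresponding points $z$ are at distance less than $\delta$. Since $K$ is connected, so is the union. This proves (a).

Choose a point of $\TT\setminus K$. Any point $z_1\in\DD$ close enough to it lies in the unbounded component of $\CC\setminus K$. Let $z_0$ be a point of $K$ nearest to $z_1$. Then $(z_0,z_1]$ lies in $\DD$ and misses $K$, which proves (b). Now apply Theorem \ref{general}.
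\end{proof}

Finally, inverses and powers can be replaced by arbitrary rational functions.

\begin{theorem}\label{rational}
Let $f$ be a nonconstant rational function. The following are equivalent:
\begin{itemize}
\item[(i)] $f(T)$ is transitive for every transitive Hilbert space operator $T$ whose spectrum contains no pole of $f$;
\item[(ii)] $f$ is a polynomial of degree one.
\end{itemize}
\end{theorem}

\begin{proof}
Clearly (ii) implies (i). Suppose that (ii) fails. It is enough to find $c>0$ and a set $K$ admissible for $f_1=cf$ with $f_1(K)=\TT$. Then Theorem \ref{general} gives a transitive $T$ such that $cf(T)$ is a contraction with spectrum $\TT$, and Theorem \ref{BCP} applies.

Suppose first that $f$ has a pole $a\in\CC$, of order $d$. Near $a$ we can write $f=h^{-d}$, where $h$ is conformal and $h(a)=0$. For small $\rho>0$ put $c=\rho^d$ and $K=h^{-1}(\rho\TT)$. Then $f_1(K)=\TT$, and near $K$ the set $G$ is given by $|h|>\rho$. The preimages under $h$ of thin annuli around $\rho\TT$ verify (a). A short segment along the outer normal of the analytic Jordan curve $K$ verifies (b).

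Otherwise $f$ is a polynomial of degree $d\ge2$. Near $\infty$ we can write $f=h^d$, where $h$ is conformal. For large $\rho$ put $c=\rho^{-d}$ and $K=h^{-1}(\{\rho e^{i\theta}:0\le\theta\le\pi\})$. Since $d\ge2$, we have $f_1(K)=\TT$. Near $K$ the set $G$ is given by $|h|<\rho$. The preimages under $h$ of thin annular sectors around the semicircle verify (a). The complement of the arc $K$ is connected, so a short normal segment pointing into $G$ verifies (b).
\end{proof}

\end{document}
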